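\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\def\bbC{\mathbb{C}}
\def\bbF{\mathbb{F}}
\def\bbN{\mathbb{N}}
\def\bbQ{\mathbb{Q}}
\def\bbZ{\mathbb{Z}}
\def\bfk{\mathbf{k}}
\def\calE{\mathcal{E}}
\def\calK{\mathcal{K}}
\def\calL{\mathcal{L}}
\def\calN{\mathcal{N}}
\def\calO{\mathcal{O}}
\def\calS{\mathcal{S}}
\def\calT{\mathcal{T}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Gr{\operatorname{Gr}}
\def\Spec{\operatorname{Spec}}
\def\eu{\operatorname{eu}}
\def\Fl{\mathrm{Fl}}
\def\BS{\mathrm{BS}}

\title{KLR-algebras, parity sheaves and point counts}
\author{Claude}
\date{Autonomous unpublished manuscript}

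\begin{document}
\begin{abstract}
We construct a single Dynkin quiver of type $A$ with the following
property. For every scheme $X$ of finite type over $\bbZ$, there is a
weight multiplicity of a simple KLR-module in large characteristic $p$,
with labels polynomial in $p$, that vanishes exactly when $p$ divides
$\#X(\bbF_p)$. In particular, the $p$-canonical basis of one fixed
quantum group detects the supersingular primes of every elliptic curve
over $\bbQ$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
All varieties and vector spaces are complex unless stated otherwise.
Fibres of morphisms carry the reduced structure. The set $\bbN$
contains $0$.

Fix a field $\bfk$. Let $\Gamma$ be the quiver $1\to2\to\cdots\to r$.
For a graded vector space $V=\bigoplus_{i=1}^rV_i$ of dimension $\nu$,
the group $G_V=\prod_iGL(V_i)$ acts on the space $E_V$ of
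representations of $\Gamma$ on $V$. Its orbits $\calO_\lambda$ are
labelled by the tuples $\lambda=(\lambda_{ij})_{1\le i\le j\le r}$,
where $\lambda_{ij}\in\bbN$ is the multiplicity of the indecomposable
representation with support $[i,j]$. We say that $\lambda$ has weight
$\nu$. A \emph{word} of weight $\nu$ is an expression
$y=(i_1^{(a_1)}\cdots i_\ell^{(a_\ell)})$, where the $i_s$ are vertices,
$a_s\in\bbN$ and $\sum_sa_si_s=\nu$. Terms with $a_s=0$ are ignored.

Let $R_{\nu,\bfk}$ be the KLR-algebra of Khovanov--Lauda \cite{KL} and
Rouquier \cite{Rou}. Each word $y$ gives an idempotent
$1_y\in R_{\nu,\bfk}$, and each $\lambda$ gives a graded simple module
$L_\bfk(\lambda)$. The indecomposable projective modules form a basis
of the positive part of the quantum group of type $A_r$. In
characteristic zero this is the canonical basis \cite{Rou,VV}. In
characteristic $p$ it is called the $p$-canonical basis, and Maksimau
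\cite{Mak} identified it with the basis of parity sheaves on the spaces
$E_V$. The graded dimension of the weight space $1_yL_\bfk(\lambda)$ is
the coefficient of the basis element $\lambda$ in the monomial
$\theta_{i_1}^{(a_1)}\cdots\theta_{i_\ell}^{(a_\ell)}$. So describing
the basis is the same problem as describing the characters of the
simple modules.

Kleshchev and Ram conjectured that these characters do not depend on
$p$, see \cite[Conj.~7.3]{KR}. Williamson found a counterexample in type
$A_5$ for $p=2$, see \cite{W1}. He then showed that the exceptional
primes for Schubert varieties grow at least exponentially with the rank
\cite{W2,W3}. This leaves the case where the type is fixed, the prime
$p$ is large and $\nu$ is arbitrary. For a fixed reductive group the
corresponding problem has an answer that is uniform in $p$, given by
Lusztig's character formula \cite{AJS} and Steinberg's tensor product
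theorem. For tilting modules, a description for large $p$ by successive
``generations'' is proposed in \cite{LW}. We show that for KLR-algebras
of a fixed, sufficiently large type, the dependence on $p$ involves the
arithmetic of all schemes of finite type over $\bbZ$.

Section 2 constructs weight spaces whose dimension can be computed in
every characteristic. Let $Q$ be an auxiliary quiver with Euler form
$\langle\ ,\ \rangle$. If $\langle\alpha,\beta\rangle=0$, then a general
representation of $Q$ of dimension $\alpha+\beta$ has a finite number
$N_Q(\alpha,\beta)$ of subrepresentations of dimension $\alpha$, see
Section \ref{subs_N}.

\begin{thm}\label{thm_sec2}
Let $Q$ be a quiver without oriented cycles and without multiple arrows.
There is an integer $r$ and a rule that assigns to each pair of
dimension vectors $\alpha,\beta$ of $Q$ a word $y$ and a label $\lambda$
of the same weight in type $A_r$, with the following properties.
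\begin{enumerate}
\item The sequence of vertices of $y$ depends only on $Q$. The exponents
of $y$ and the entries of $\lambda$ are $\bbZ$-linear functions of
$(\alpha,\beta)$.
\item If $\langle\alpha,\beta\rangle=0$, then for every field $\bfk$ we
have
$$
\dim 1_yL_\bfk(\lambda)=
\begin{cases}
1&\text{if }N_Q(\alpha,\beta)\ne0\text{ in }\bfk,\\
0&\text{if }N_Q(\alpha,\beta)=0\text{ in }\bfk.
\end{cases}
$$
\end{enumerate}
\end{thm}

In Section 3 we compute the numbers $N_Q(\alpha,\beta)$ modulo $p$ for
one particular quiver $Q$. This gives our main result. A
\emph{polynomial family} in type $A_r$ is a pair
$$
y(t)=(i_1^{(a_1(t))}\cdots i_\ell^{(a_\ell(t))}),\qquad
\lambda(t)=(\lambda_{ij}(t)),\qquad a_s,\lambda_{ij}\in\bbZ[t],
$$
whose values at all large primes are a word and a label of the same
weight.

\begin{thm}\label{thm_sec3}
There exist an integer $r$ and a sequence $(i_1,\dots,i_\ell)$ of
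vertices of the quiver of type $A_r$ with the following property. For
every scheme $X$ of finite type over $\bbZ$ there is a polynomial family
$(y(t),\lambda(t))$ with this sequence of vertices such that, for all
sufficiently large primes $p$,
$$
\dim 1_{y(p)}L_\bfk(\lambda(p))=
\begin{cases}
1&\text{if }\operatorname{char}\bfk=0,\\
1&\text{if }\operatorname{char}\bfk=p\text{ and }p\nmid\#X(\bbF_p),\\
0&\text{if }\operatorname{char}\bfk=p\text{ and }p\mid\#X(\bbF_p).
\end{cases}
$$
\end{thm}

Neither $r$ nor the sequence of vertices depends on $X$ or on $p$. The
construction is explicit and gives $r<3\cdot10^6$. We have not tried to
make $r$ small.

\begin{coro}\label{coro_intro}
Let $r$ be as in Theorem \ref{thm_sec3} and let $E$ be an elliptic curve
over $\bbQ$. There is a polynomial family in type $A_r$ such that, for
large $p$, the space $1_{y(p)}L_{\bbF_p}(\lambda(p))$ is zero if and only
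if $E$ is supersingular at $p$.

If $E$ has no complex multiplication, then the dimension of this space is
not determined for large $p$ by the residue of $p$ modulo any fixed
integer. More generally, it is not determined by the Frobenius class of
$p$ in any fixed finite Galois extension of $\bbQ$.
\end{coro}

The closest earlier work is that of Williamson \cite{W2,W3}, who realizes
certain numbers of Schubert calculus as $1\times1$ intersection forms.
We take two ideas from it: to look for a smooth fibre of half dimension,
and to control this fibre by auxiliary strands that are forced to cross.
In those papers the rank grows with the degree of the Schubert
calculation. In Theorem \ref{thm_sec2} the rank depends only on $Q$, and
in Section 3 we remove the dependence on $X$ as well, using the Frobenius
morphism. In spirit, Theorem \ref{thm_sec3} is close to the universality
theorem of Belkale and Brosnan \cite{BB} for graph hypersurfaces. We make
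no claim about tilting modules for a fixed reductive group, and we do not
know whether a similar statement holds for them.

\section{Weight spaces and subrepresentations}

\subsection{Reminder on KLR-algebras}
For a word $y=(i_1^{(a_1)}\cdots i_\ell^{(a_\ell)})$, let
$\widetilde F_y$ be the variety of pairs formed by an element $x\in E_V$
and an $x$-stable graded flag $0=V^0\subset\cdots\subset V^\ell=V$ such
that $V^s/V^{s-1}$ has dimension $a_si_s$. It is smooth and connected,
and the projection $\pi_y\colon\widetilde F_y\to E_V$ is proper. Put
$\calL_y=\pi_{y*}\underline\bfk$. Let $\calE(\lambda)$ be the
$G_V$-equivariant parity sheaf with support $\overline{\calO_\lambda}$,
see \cite{JMW}. Its restriction to $\calO_\lambda$ is a shift of the
constant sheaf. We use the following result, see
\cite[Thm.~1.1, Sec.~3.10--3.11]{Mak}.

\begin{thm}\label{thm_Mak}
Each $\calL_y$ is a direct sum of shifts of the sheaves
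$\calE(\lambda)$. The category of all such direct sums is anti-equivalent
to the category of finitely generated graded projective
$R_{\nu,\bfk}$-modules, compatibly with shifts. This functor takes
$\calL_y$ to a shift of $R_{\nu,\bfk}1_y$.
\end{thm}

By definition, $L_\bfk(\lambda)$ is the simple quotient of the projective
module that corresponds to $\calE(\lambda)$. It is finite dimensional
and absolutely simple by \cite{KL}. Hence $\dim1_yL_\bfk(\lambda)$ is the
number of indecomposable summands of $\calL_y$ that are shifts of
$\calE(\lambda)$.

\subsection{Smooth fibres}
We write $\eu(\calN)$ for the top Chern class of a vector bundle $\calN$.
The next lemma is a case of the theory of intersection forms, see
\cite[Sec.~3]{JMW} and \cite[Sec.~3]{W3}. We include the short proof.

\begin{lem}\label{lem_euler}
Let $x\in\calO_\lambda$. Assume that $F=\pi_y^{-1}(x)$ is smooth and
connected of dimension $d$, and that
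$\dim\widetilde F_y=\dim\calO_\lambda+2d$. Let $\calN$ be the restriction
to $F$ of the normal bundle of $Z=\pi_y^{-1}(\calO_\lambda)$ in
$\widetilde F_y$. Then $\dim1_yL_\bfk(\lambda)$ is $1$ if the integer
$\int_F\eu(\calN)$ is nonzero in $\bfk$, and it is $0$ otherwise.
\end{lem}
\begin{proof}
The variety $Z$ is a homogeneous fibration over $\calO_\lambda$ with
fibre $F$. So it is smooth and connected, of codimension $d$. Let $U$ be
the complement of $\overline{\calO_\lambda}\setminus\calO_\lambda$ in
$E_V$, and let $i\colon\calO_\lambda\to U$ be the closed embedding. Put
$\calK=i_*\underline\bfk$ and $\calL=\calL_y|_U$.

The restriction of $\calE(\mu)$ to $U$ is zero or indecomposable, see
\cite[Prop.~2.11]{JMW}. Comparing supports, we see that it is a shift of
$\calK$ exactly when $\mu=\lambda$. So we must count the shifts of
$\calK$ in $\calL$. Since $\End(\calK)=\bfk$, the multiplicity of
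$\calK[-j]$ is the rank of the composition pairing
$$
\Hom(\calL,\calK[-j])\times\Hom(\calK[-j],\calL)\to\bfk.
$$
By base change and the Thom isomorphism we have
$i^*\calL=\pi_{y*}\underline\bfk_Z$ and
$i^!\calL=\pi_{y*}\underline\bfk_Z[-2d]$. By adjunction, the two spaces
above are therefore $\mathrm H^{2d-j}_{G_V}(Z,\bfk)$ and
$\mathrm H^{j-2d}_{G_V}(Z,\bfk)$. One of them vanishes unless $j=2d$. For
$j=2d$ both have dimension one. They are spanned by the integration map
$\pi_{y*}\underline\bfk_Z\to\underline\bfk[-2d]$ and by the unit
$\underline\bfk\to\pi_{y*}\underline\bfk_Z$ respectively. The natural map
$i^!\calL\to i^*\calL$ is the multiplication by the Euler class of the
normal bundle of $Z$. So the pairing of these two generators is
$\int_F\eu(\calN)$.
\end{proof}

\subsection{Bott--Samelson varieties}\label{subs_BS}
Let $W$ be a finite dimensional vector space and let $m\ge1$. We consider
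flags
$$
P=(0=P_0\subset P_1\subset\cdots\subset P_{2m}=W),
$$
in which equal members are allowed. The \emph{type} of $P$ is the
sequence $(\dim P_j/P_{j-1})_j$. The \emph{coarse flag} of $P$ is
$\overline P=(P_0\subset P_2\subset\cdots\subset P_{2m})$.

Fix integers $j_1,\dots,j_L\in[1,2m-1]$ and types $d^0,\dots,d^L$. Assume
that the $j$th partial sums of $d^{l-1}$ and $d^l$ agree for $j\ne j_l$.
Put
$$
\BS=\{(P^0,\dots,P^L);\ P^l\text{ has type }d^l,\
P^l_j=P^{l-1}_j\text{ for }j\ne j_l\}.
$$
We say that the $l$th move \emph{replaces} the member $P_{j_l}$. The
variety $\BS$ is a tower of Grassmannian bundles over the variety of
flags of type $d^0$. The relative tangent bundle of the $l$th step is
\begin{equation}\label{eq_tangent}
\Hom(P^l_j/P^l_{j-1},\,P^l_{j+1}/P^l_j),\qquad j=j_l.
\end{equation}
Let $\Fl$ and $\Fl'$ be the flag varieties that contain $\overline{P^0}$
and $\overline{P^L}$. We have a $GL(W)$-equivariant morphism
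$$
\varpi\colon\BS\to\Fl\times\Fl',\qquad
(P^0,\dots,P^L)\mapsto(\overline{P^0},\overline{P^L}).
$$
It is standard to encode a pair of flags by a representation of a quiver
of type $A$, see for instance \cite{W1}. We need to encode the morphism
$\varpi$ too.

\begin{lem}\label{lem_BS}
Put $r=L+2m-1$. There are a word $y$ in type $A_r$, a $G_V$-stable open
subset $E^\circ\subset E_V$ and a smooth surjective morphism
$\rho\colon E^\circ\to\Fl\times\Fl'$ with the following properties.
\begin{itemize}
\item[(a)] The preimage under $\rho$ of a $GL(W)$-orbit is a $G_V$-orbit.
\item[(b)] Over $E^\circ$, the morphism $\pi_y$ is the base change of
$\varpi$ by $\rho$.
\item[(c)] Each exponent of $y$ is zero or an entry of one of the types
$d^l$. The choice of this entry and the sequence of vertices of $y$
depend only on $m,j_1,\dots,j_L$.
\end{itemize}
\end{lem}
\begin{proof}
For each vertex $c$ and each $j\in[0,2m]$ we define an integer
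$\delta_c(j)$ by
$$
\delta_s(j)=\dim P^0_{\min(j,2s)},\quad
\delta_{m+l}(j)=\dim P^l_j,\quad
\delta_{m+L+s}(j)=\dim P^L_{\max(j,2s)}/P^L_{2s},
$$
where $s\in[1,m-1]$ and $l\in[0,L]$. Take $\dim V_c=\delta_c(2m)$ and
$V_m=W$.

Consider the symbols $(c,j)$ with $c\in[1,r]$ and $j\in[1,2m]$. For each
$c<r$ we order the symbols of $c$ and $c+1$ by
$$
(c+1,1)<(c,1)<(c+1,2)<(c,2)<\cdots<(c+1,2m)<(c,2m),
$$
with one exception. If $c=m+l-1$ with $l\in[1,L]$, we exchange the two
consecutive symbols $(c,j_l)$ and $(c+1,j_l+1)$. All these orders induce
the natural order on the symbols of each vertex. So they extend to a
total order, which we get by inserting the symbols of the vertices
$1,2,\dots,r$ in turn. Let $y$ be the word obtained from this total order
on replacing $(c,j)$ by $c^{(a)}$ with $a=\delta_c(j)-\delta_c(j-1)$.
Then (c) holds.

A point of $\widetilde F_y$ consists of $x\in E_V$ and of a flag
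$(U^c_j)_j$ in each $V_c$ with $\dim U^c_j=\delta_c(j)$. The stability
condition reads $x(U^c_j)\subset U^{c+1}_j$ for all $c<r$ and all $j$,
except for the pairs $(c,j)=(m+l-1,j_l)$. For these pairs it reads
$x(U^c_j)\subset U^{c+1}_{j+1}$, which follows from the condition for
$(c,j+1)$.

Let $E^\circ$ be the set of all $x$ whose first $m-1$ maps are injective,
whose next $L$ maps are bijective and whose last $m-1$ maps are
surjective. For $x\in E^\circ$ we use $x$ to identify
$V_m,\dots,V_{m+L}$ with $W$. Let $\rho(x)$ consist of the flag of the
images of the maps $V_s\to W$ and the flag of the kernels of the maps
$W\to V_{m+L+s}$. Then $\rho$ is a principal bundle for the group
$\prod_{c\ne m}GL(V_c)$. This gives (a).

Over $x\in E^\circ$, the flags $P^l=U^{m+l}$ form a point of $\BS$. For
$s<m$, the image of $U^s_j=U^s_{\min(j,2s)}$ in $W$ lies in
$P^0_{\min(j,2s)}$ and has the same dimension. So the flags
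$U^1,\dots,U^{m-1}$ exist if and only if $\overline{P^0}$ is the flag of
images, and then they are unique. Dually, the flags $U^{m+L+s}$ exist if
and only if $\overline{P^L}$ is the flag of kernels, and then they are
unique. This gives (b).
\end{proof}

\begin{rk}\label{rk_lambda}
Suppose that $W$ is a direct sum of $m$ subspaces, and that a point
$z\in\Fl\times\Fl'$ is given by the partial sums of these subspaces in
two different orders. Let $\calO_\lambda$ be the preimage of the orbit of
$z$. A subspace that has position $s$ in the first order and position
$s'$ in the second one contributes its dimension to the entry
$\lambda_{s,\,m+L+s'-1}$. All other entries of $\lambda$ are zero.
\end{rk}

\subsection{The numbers $N_Q(\alpha,\beta)$}\label{subs_N}
Let $Q$ be a quiver with vertex set $Q_0$ and arrow set $Q_1$. An arrow
$h$ goes from $h'$ to $h''$. For $\alpha,\beta\in\bbN^{Q_0}$ put
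$$
\langle\alpha,\beta\rangle=\sum_{v\in Q_0}\alpha_v\beta_v-
\sum_{h\in Q_1}\alpha_{h'}\beta_{h''}.
$$
Let $W_v$ be a vector space of dimension $\alpha_v+\beta_v$, and let
$\Gr_v$ be the Grassmannian of its subspaces of dimension $\alpha_v$.
Denote by $\calS_v$ and $\calT_v$ the tautological subbundle and quotient
bundle on $\Gr_v$.

\begin{df}
If $\langle\alpha,\beta\rangle=0$, we put
$$
N_Q(\alpha,\beta)=\int_{\prod_v\Gr_v}\ \prod_{h\in Q_1}
\eu\Hom(\calS_{h'},\calT_{h''}).
$$
\end{df}

A representation $M$ of $Q$ on the spaces $W_v$ gives a section of
$\bigoplus_h\Hom(\calS_{h'},\calT_{h''})$. The zero scheme of this
section parametrizes the subrepresentations $S\subset M$ of dimension
$\alpha$, and its tangent space at $S$ is $\Hom_Q(S,M/S)$. For general
$M$ it consists of $N_Q(\alpha,\beta)$ points, see \cite{CB,DSW}. In the
proofs we use only the definition by the integral.

\subsection{Contacts and crossings}\label{subs_wiring}
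In the rest of Section 2, the quiver $Q$ is as in Theorem
\ref{thm_sec2}. Number its vertices by $1,\dots,n$ so that $h'>h''$ for
every arrow $h$. List the arrows as $h_1,\dots,h_K$, in decreasing
lexicographic order of the pairs $(h'',h')$. These pairs are distinct.

We call \emph{blocks} the elements of $Q_0\sqcup Q_1$, and we put
$m=n+K$. For an arrow $h$, let $W_h$ be a copy of $W_{h''}$. Put
$\alpha_h=\alpha_{h''}$ and $\beta_h=\beta_{h''}$, and define
$\Gr_h,\calS_h,\calT_h$ accordingly. Let $W=\bigoplus_BW_B$ be the sum
over all blocks.

We define total orders $\sigma_0,\dots,\sigma_K$ on the blocks, which we
read from bottom to top. In $\sigma_0$ the vertices are in increasing
order. The arrows with target $v$ are placed directly above $v$, in the
order of the list. The order $\sigma_k$ is obtained from $\sigma_{k-1}$
by moving $h_k$ upwards until it is directly below the vertex $h_k'$. We
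call this operation \emph{step $k$}. We say that $h_k$ \emph{crosses}
the blocks that it passes.

\begin{lem}\label{lem_wiring}
In $\sigma_{k-1}$ the block $h_k$ is directly above $h_k''$. No two
blocks cross more than once.
\end{lem}
\begin{proof}
Vertices never move. So, before its own step, an arrow with target $v$
stays between $v$ and $v+1$. Put $v=h_k''$. An earlier arrow with target
$v$ has its source larger than $h_k'\ge v+1$, so it has been moved above
$v+1$. The other earlier arrows have always been above $v+1$. This proves
the first statement.

Only two arrows $h_k,h_s$ with $k<s$ could cross twice, at the steps $k$
and $s$. Suppose that they cross at step $k$. Then $h_s$ is above $h_k$
in $\sigma_{k-1}$, so $h_s''\ge h_k''$. Hence $h_s''=h_k''$ and
$h_s'<h_k'$. After step $k$, the block $h_k$ stays above the vertex
$h_s'$. So $h_s$ does not reach it at step $s$.
\end{proof}

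To an order $\sigma=(B_1<\cdots<B_m)$ we attach the type
$(\alpha_{B_1},\beta_{B_1},\dots,\alpha_{B_m},\beta_{B_m})$. We also
attach to it the \emph{standard} coarse flag $W^\sigma$, whose members
are the spaces $W_{B_1}\oplus\cdots\oplus W_{B_j}$.

\begin{df}
Let $A=B_j$ and $B=B_{j+1}$ be neighbouring blocks.
\begin{itemize}
\item A \emph{contact} of $A$ and $B$ is one move that replaces $P_{2j}$.
It changes neither the type nor the order.
\item A \emph{crossing} of $A$ and $B$ consists of four moves that
replace $P_{2j}$, $P_{2j-1}$, $P_{2j+1}$, $P_{2j}$ in turn. Each of them
exchanges the two adjacent entries of the type:
\begin{multline*}
(\alpha_A,\beta_A,\alpha_B,\beta_B)\to
(\alpha_A,\alpha_B,\beta_A,\beta_B)\to
(\alpha_B,\alpha_A,\beta_A,\beta_B)\\
\to(\alpha_B,\alpha_A,\beta_B,\beta_A)\to
(\alpha_B,\beta_B,\alpha_A,\beta_A).
\end{multline*}
A crossing exchanges $A$ and $B$ in the order.
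\end{itemize}
\end{df}

Both operations replace only one member of the coarse flag, namely the
one between $A$ and $B$.

We now fix the data of Section \ref{subs_BS}. We start with the type of
$\sigma_0$. For $k=1,\dots,K$ we make a contact of $h_k''$ and $h_k$,
then the crossings of step $k$, and then a contact of $h_k$ and $h_k'$.
The resulting sequence $j_1,\dots,j_L$ depends only on $Q$, and
\begin{equation}\label{eq_L}
L\le K(4m+2).
\end{equation}
Put $z=(W^{\sigma_0},W^{\sigma_K})$ and let $\calO$ be the $GL(W)$-orbit
of $z$. By Lemma \ref{lem_wiring}, the crossings correspond bijectively
to the pairs of blocks that $\sigma_0$ and $\sigma_K$ order differently.
Hence
\begin{equation}\label{eq_dimO}
\dim\calO=\dim\Fl+\sum_{\text{crossings of }A,B}\dim W_A\cdot\dim W_B.
\end{equation}

\subsection{The fibre}
\begin{lem}\label{lem_standard}
At each point of $\varpi^{-1}(z)$, the coarse flags before and after each
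contact and each crossing are standard.
\end{lem}
\begin{proof}
At a given moment, let $Y^-(B)\subset Y^+(B)$ be the members of the
coarse flag directly below and directly above a block $B$. They are not
changed by a contact or a crossing of two other blocks. When another
block crosses $B$ from below, the new spaces $Y^\pm(B)$ are contained in
the old ones.

We argue by induction on $k$. Assume that the coarse flag is standard at
the beginning of step $k$. Put $h=h_k$ and $v=h''$. We denote by
$Y_0^\pm$, $Y_1^\pm$ and $Y_2^\pm$ the values of $Y^\pm$ at the beginning
of step $k$, at the end of step $k$ and at the end of step $K$. The
spaces $Y_0^\pm(B)$ and $Y_2^\pm(B)$ are standard.

First we show that the spaces $Y_1^\pm(h)$ are standard. They contain
$Y_0^-(v)$, because this member is not replaced during step $k$. After
step $k$, the block $h$ takes part in no contact, and it can only be
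crossed from below. So we have
\begin{equation}\label{eq_contain}
Y_1^\pm(h)\supset Y_0^-(v)+Y_2^\pm(h).
\end{equation}
Let $B$ be a block below $h$ in $\sigma_k$. If $B$ is below $v$, then
$W_B\subset Y_0^-(v)$. Otherwise $B=v$, or $h$ has crossed $B$ at step
$k$. In both cases $B$ is still below $h$ in $\sigma_K$, by Lemma
\ref{lem_wiring}, and so $W_B\subset Y_2^-(h)$. We also have
$W_h\subset Y_2^+(h)$. By \eqref{eq_contain}, each of the spaces
$Y_1^\pm(h)$ contains the corresponding standard space. They are equal
by dimension.

The other members replaced during step $k$ become $Y_1^+(v)$ and
$Y_1^+(B)$, where $B$ runs over the blocks crossed by $h$. We have
$$
Y_1^+(v)\subset Y_0^+(h)\cap Y_1^-(h),\qquad
Y_1^+(B)\subset Y_0^+(B)\cap Y_1^-(h).
$$
The right hand sides are the corresponding standard spaces for
$\sigma_k$. So both inclusions are equalities, and the coarse flag is
standard at the end of step $k$.

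Finally, each member of the coarse flag is replaced by at most one
contact or crossing during step $k$. So at an intermediate moment each
member has either its initial or its final value. This is its standard
value for the order at that moment.
\end{proof}

\begin{lem}\label{lem_fibre}
The fibre $F=\varpi^{-1}(z)$ is isomorphic to $\prod_B\Gr_B$. At the
point $(S_B)_B$, before and after each contact or crossing, we have
$P_{2j-1}=P_{2j-2}\oplus S_{B_j}$, where $B_1<\cdots<B_m$ is the current
order.
\end{lem}
\begin{proof}
By Lemma \ref{lem_standard}, at each of these moments the flag is given
by a collection of subspaces $S_B\in\Gr_B$. A contact does not change
this collection. Consider a crossing of $A$ and $B$. We may work in the
subquotient $W_A\oplus W_B$. Let $S_A,S_B$ and $S_A',S_B'$ be the
subspaces before and after the crossing. Let $U$ be the member introduced
by the first of the four moves. The conditions that define $\BS$ are
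$$
S_A\subset U\subset W_A\oplus S_B,\qquad
S_B'\subset U\subset S_A'\oplus W_B.
$$
They say that $S_A\oplus S_B'\subset U\subset S_A'\oplus S_B$. This holds
if and only if $S_A'=S_A$, $S_B'=S_B$ and $U=S_A\oplus S_B$. So the
initial collection is arbitrary, and it determines all the flags
algebraically.
\end{proof}

\subsection{The normal bundle}
Let $\calN$ be the restriction to $F$ of the normal bundle of
$\varpi^{-1}(\calO)$ in $\BS$.

\begin{lem}\label{lem_normal}
In the Grothendieck group of vector bundles on $F$ we have
$$
[\calN]=\sum_{h\in Q_1}\Big([\Hom(\calT_{h''},\calS_h)]+
[\Hom(\calT_h,\calS_{h'})]\Big).
$$
\end{lem}
\begin{proof}
We compute the class of $T\BS|_F$ from the tower of Grassmannian bundles.
The variety of flags $P^0$ contributes $TF$ and a trivial bundle of rank
$\dim\Fl$. By \eqref{eq_tangent}, a contact of $A$ and $B$ contributes
$\Hom(\calT_A,\calS_B)$. The four moves of a crossing contribute
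$$
\Hom(\calS_B,\calT_A),\quad\Hom(\calS_B,\calS_A),\quad
\Hom(\calT_B,\calT_A),\quad\Hom(\calT_B,\calS_A).
$$
The sum of these four classes is the class of the trivial bundle
$\Hom(W_B,W_A)$. By \eqref{eq_dimO}, the trivial contributions have total
rank $\dim\calO$. On the other hand, the tangent bundle of
$\varpi^{-1}(\calO)$ restricts on $F$ to an extension of a trivial bundle
of rank $\dim\calO$ by $TF$. So only the contacts contribute to
$[\calN]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sec2}]
Let $r$ and $y$ be given by Lemma \ref{lem_BS} for the data of Section
\ref{subs_wiring}. Define $\lambda$ by $\calO_\lambda=\rho^{-1}(\calO)$.
Part (1) follows from Lemma \ref{lem_BS}(c) and Remark \ref{rk_lambda}.

Assume that $\langle\alpha,\beta\rangle=0$. By Lemmas \ref{lem_fibre} and
\ref{lem_normal}, the number $d=\dim F$ satisfies
$$
d=\sum_{v\in Q_0}\alpha_v\beta_v+\sum_{h\in Q_1}\alpha_h\beta_h
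=\sum_{h\in Q_1}(\alpha_{h'}\beta_{h''}+\alpha_h\beta_h)
=\operatorname{rank}\calN.
$$
So $\dim\BS=\dim\calO+2d$. The fibre, the normal bundle and the
difference of these dimensions are preserved by the smooth base change
$\rho$. Hence Lemma \ref{lem_euler} applies. Dualizing the bundles in
Lemma \ref{lem_normal}, we get
$$
\int_F\eu(\calN)=(-1)^d\int_F\ \prod_{h\in Q_1}
\eu\Hom(\calS_h,\calT_{h''})\cdot\eu\Hom(\calS_{h'},\calT_h).
$$
The identity map $W_h\to W_{h''}$ gives a section of
$\Hom(\calS_h,\calT_{h''})$ that vanishes transversally along the
diagonal of $\Gr_h\times\Gr_{h''}$. On this diagonal we have
$\calT_h=\calT_{h''}$. So $\int_F\eu(\calN)=(-1)^dN_Q(\alpha,\beta)$.
This proves (2).
\end{proof}

\section{Point counts}
We write $[x^D]f$ for the coefficient of the monomial $x^D$ in a
polynomial or a power series $f$.

\subsection{Multiple arrows}
Theorem \ref{thm_sec2} needs a fixed quiver $Q$. In this section we show
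that a large number of parallel arrows can be traded for a large
dimension vector. For a vector space $E$, let $E[t]_{<b}$ be the space of
polynomials of degree less than $b$ with coefficients in $E$.

\begin{lem}\label{lem_Kronecker}
Let $b\ge1$ and $u\ge0$. Let $S\subset E[t]_{<b}$ be a finite dimensional
subspace such that $\dim S\ge bu$ and $\dim(S+tS)\le\dim S+u$. Then
$S=U[t]_{<b}$ for a subspace $U\subset E$ of dimension $u$.
\end{lem}
\begin{proof}
If $b=1$, then $\dim(S+tS)=2\dim S$, so $\dim S=u$. Let $b>1$. The space
$S'=\{f\in S;\ tf\in S\}$ lies in $E[t]_{<b-1}$, and
$$
\dim S'=2\dim S-\dim(S+tS)\ge\dim S-u\ge(b-1)u.
$$
Since $S'+tS'\subset S$, we have $\dim(S'+tS')\le\dim S\le\dim S'+u$. By
induction, $S'=U[t]_{<b-1}$ with $\dim U=u$. Then $S$ contains
$S'+tS'=U[t]_{<b}$, and $\dim S\le\dim S'+u=bu$.
\end{proof}

\begin{df}\label{df_replace}
Let $b\in\bbN$ and $\varepsilon\in\{0,1\}$. Let $Q$ be a quiver with
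dimension vectors $\alpha,\beta$. Fix two distinct vertices $w,v$ and a
set of $b(b+\varepsilon)$ arrows from $w$ to $v$. To \emph{resolve} this
set, we delete it and add three vertices $s_1,s_2,s_3$ and five arrows
$$
w\to s_1,\qquad s_1\to s_2,\qquad s_2\to s_3,\qquad s_1\to s_3,\qquad
s\to v.
$$
Here $s=s_1$ if $\varepsilon=0$, and $s=s_3$ if $\varepsilon=1$. We
extend $\alpha$ by
$$
\alpha_{s_1}=\alpha_{s_2}=b^2\alpha_w,\qquad
\alpha_{s_3}=b(b+1)\alpha_w,
$$
and we extend $\beta$ by the same formulas.
\end{df}

The added vertices and arrows do not depend on $b$. We add them even if
$b=0$.

\begin{lem}\label{lem_replace}
Resolving a set of arrows does not change $\langle\alpha,\beta\rangle$.
If this number is zero, it does not change $N_Q(\alpha,\beta)$ either.
\end{lem}
\begin{proof}
The case $b=0$ is clear, so let $b\ge1$. Consider the representation $C$
of the triangle $s_1,s_2,s_3$ with
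$$
C_1=C_2=\bbC[t]_{<b},\qquad C_3=\bbC[t]_{<b+1}.
$$
The arrow $s_2\to s_3$ acts by multiplication by $t$, and the two other
arrows act by inclusion. An endomorphism of $C$ is the multiplication by
a polynomial $g$ with $\deg(t^bg)\le b$. So $\End(C)=\bbC$.

Let $Q'$ be the quiver formed by $w,s_1,s_2,s_3$ and the first four new
arrows. Extend $C\otimes C_1^*$ to a representation $M$ of $Q'$ by
$M_w=\bbC$ and by the coevaluation map $\bbC\to C_1\otimes C_1^*$. An
endomorphism of $M$ acts on $C\otimes C_1^*$ as $1\otimes\psi$ with
$\psi\in\End(C_1^*)$. It commutes with the coevaluation, so $\psi$ is the
scalar by which it acts on $M_w$. Thus $\End(M)=\bbC$.

The representation $M\otimes W_w$ gives a section of the bundle
$\bigoplus_{h\in Q'_1}\Hom(\calS_{h'},\calT_{h''})$ on
$\Gr_w\times\Gr_{s_1}\times\Gr_{s_2}\times\Gr_{s_3}$. Let $Z$ be its zero
scheme and let $S\in Z$. Apply Lemma \ref{lem_Kronecker} to $S_{s_1}$,
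with $E=C_1^*\otimes W_w$ and $u=b\alpha_w$. We get
$S_{s_i}=C_i\otimes U$ for $i=1,2,3$, where $\dim U=b\alpha_w$. The
condition given by $w\to s_1$ says that $C_1^*\otimes S_w\subset U$. So
$U=C_1^*\otimes S_w$ and $S=M\otimes S_w$. Hence the reduced scheme of
$Z$ is isomorphic to $\Gr_w$. The tangent space of $Z$ at $S$ is
$$
\Hom_{Q'}(M\otimes S_w,M\otimes W_w/S_w)=\Hom(S_w,W_w/S_w),
$$
so $Z$ is smooth.

The codimension of $Z$ is $(2b^4+b^2(b+1)^2)\alpha_w\beta_w$. The rank of
the bundle is $(b^2+b^4+2b^3(b+1))\alpha_w\beta_w$. These two numbers are
equal, so the Euler class of the bundle is the class of $Z$. On $Z$ we
have $\calS_s\simeq\calS_w^{\oplus b(b+\varepsilon)}$. So the bundle
attached to the fifth arrow restricts to the sum of the bundles attached
to the deleted arrows. Both statements follow.
\end{proof}

\subsection{Coefficients of polynomials}
Let $x_0,\dots,x_n$ be variables. For a formal combination
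$A=\sum_ia_ix_i$ with $a_i\in\bbZ$, put
$$
e_d[A]=[t^d]\prod_{i=0}^n(1+x_it)^{a_i}\in\bbZ[x_0,\dots,x_n].
$$
This polynomial is homogeneous of degree $d$.

Let $q$ be a power of a prime $p$. Let $J$ be a finite nonempty set. For
each $j\in J$ fix a combination $A_j=\sum_ia_{ij}x_i$ and integers
$d_j,\kappa_j$. Fix also $D=(D_0,\dots,D_n)\in\bbN^{n+1}$. We assume that
\begin{equation}\label{eq_assume}
a_{ij}\ge-1,\qquad0\le d_j<q,\qquad0\le\kappa_j\le q,\qquad
\sum_iD_i=\sum_jd_j\kappa_j.
\end{equation}
Let $Q$ be the quiver with vertex set $[0,n]\sqcup J$ and with
$$
m_{ij}=q(a_{ij}+q)
$$
arrows from $i\in[0,n]$ to $j\in J$. Note that
$m_{ij}\ge q(q-1)\ge qd_j$. Define two dimension vectors by
\begin{equation}\label{eq_dimvect}
\alpha_i=1,\qquad\beta_i=qD_i,\qquad
\alpha_j=\sum_im_{ij}-qd_j,\qquad\beta_j=\kappa_j.
\end{equation}

\begin{lem}\label{lem_coeff}
We have $\langle\alpha,\beta\rangle=0$ and $N_Q(\alpha,\beta)>0$.
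Moreover,
$$
N_Q(\alpha,\beta)\equiv[x^D]\prod_{j\in J}e_{d_j}[A_j]^{\kappa_j}
\pmod p.
$$
\end{lem}
\begin{proof}
We have $\langle\alpha,\beta\rangle=q\sum_iD_i-q\sum_jd_j\kappa_j=0$.

The variety $\Gr_i$ is a projective space of dimension $qD_i$, with
hyperplane class $\xi_i=c_1(\calS_i^*)$. Fix $j$ and write $d=d_j$,
$\kappa=\kappa_j$. Let $z_1,\dots,z_\kappa$ be the Chern roots of
$\calT_j$. Let $\Xi$ be the alphabet in which each $\xi_i$ is repeated
$m_{ij}$ times. It has $\alpha_j+qd$ letters. By the dual Cauchy identity
\cite[Ch.~I, \S4]{Mac}, the arrows with target $j$ contribute
$$
\prod_{k=1}^\kappa\prod_{\xi\in\Xi}(z_k+\xi)
=\sum_\mu s_\mu(\Xi)\,s_{\widehat\mu}(z).
$$
Here $\mu$ runs over the partitions in the rectangle
$(\kappa^{\alpha_j+qd})$, and $\widehat\mu$ is the transpose of the
complement of $\mu$. The integral of $s_{\widehat\mu}(z)$ over $\Gr_j$ is
$1$ if $\widehat\mu=(\alpha_j^\kappa)$, and $0$ otherwise. So integration
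over $\Gr_j$ gives the polynomial
$$
\Theta_j(\xi)=s_{(\kappa^{qd})}(\Xi)
=\det\big(e_{qd-k+l}(\Xi)\big)_{1\le k,l\le\kappa},
$$
where the second equality is the dual Jacobi--Trudi formula. Therefore
\begin{equation}\label{eq_NTheta}
N_Q(\alpha,\beta)=[\xi^{qD}]\prod_{j\in J}\Theta_j(\xi).
\end{equation}

Every monomial $\xi^c$ of degree $qd\kappa$ has a positive coefficient in
$\Theta_j$. Indeed, this coefficient is the sum of the products
$\prod_is_{\mu^i/\mu^{i-1}}(1^{m_{ij}})$ over all chains of partitions
$$
\emptyset=\mu^{-1}\subset\mu^0\subset\cdots\subset\mu^n=(\kappa^{qd}),
\qquad|\mu^i/\mu^{i-1}|=c_i.
$$
Such chains exist. Each factor is positive, because the skew shape has at
most $qd\le m_{ij}$ rows. By \eqref{eq_NTheta} we get
$N_Q(\alpha,\beta)>0$.

Modulo $p$ we have
$$
\sum_ke_k(\Xi)t^k=\prod_i(1+\xi_it)^{q(a_{ij}+q)}
\equiv\prod_i(1+\xi_i^qt^q)^{a_{ij}}(1+\xi_i^{q^2}t^{q^2}).
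$$
So $e_k(\Xi)\equiv0$ unless $q$ divides $k$. Since $\kappa\le q$, the
matrix that defines $\Theta_j$ is diagonal modulo $p$. Since $d<q$, its
diagonal entry $e_{qd}(\Xi)$ is congruent to the value of $e_d[A_j]$ at
$x_i=\xi_i^q$. Substituting this in \eqref{eq_NTheta} gives the
congruence.
\end{proof}

\begin{rk}
Elliptic curves are already visible here. Take $q=p\ge5$ and
$k=(p-1)/2$. Lemma \ref{lem_coeff} applies to
$$
[x_0^kx_1^k]\,(x_0+x_1)^k(x_0+4x_1)^k=\sum_l\binom kl^24^l.
$$
Up to sign, this is the Hasse invariant of the curve $y^2=x(x-1)(x-4)$.
\end{rk}

\subsection{Substitution}
Modulo $p$, substituting for a variable is a special case of taking a
coefficient.

\begin{lem}\label{lem_subst}
Let $R$ be a commutative $\bbF_p$-algebra and let $q$ be a power of $p$.
For $a\in R$ and for $f\in R[u]$ of degree less than $q$ we have
$$
[u^{q-1}]\,(u-a)^{q-1}f(u)=f(a).
$$
\end{lem}
\begin{proof}
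We have $(u-a)^{q-1}=(u^q-a^q)/(u-a)=\sum_{k=0}^{q-1}a^ku^{q-1-k}$.
\end{proof}

\subsection{The universal quiver}
Consider the following six polynomials in $w_1,w_2,w_3$:
$$
\varphi_1=w_1,\quad\varphi_2=w_2,\quad\varphi_3=w_3,\quad
\varphi_4=w_2-w_3,\quad\varphi_5=1,\quad\varphi_6=w_2-w_2^2.
$$

\begin{df}
A \emph{datum} $\Delta$ consists of even positive integers $n_1,n_2,n_3$
and of polynomials $M_1,\dots,M_6,H\in\bbZ[t]$ that are nonnegative at
all large integers. For a large prime $p$, put $P_i=p^{n_i}$ and
$$
c_\Delta(p)=[u^{H(p)}]\prod_{j=1}^6
\big(u-\varphi_j(u^{P_1},u^{P_2},u^{P_3})\big)^{M_j(p)}\in\bbF_p.
$$
\end{df}

\begin{thm}\label{thm_quiver}
There is a quiver $Q$ without oriented cycles and without multiple
arrows, with $376$ vertices and $600$ arrows, that has the following
property. For each datum $\Delta$ there are
$\alpha(t),\beta(t)\in\bbZ[t]^{Q_0}$ such that, for all large primes $p$,
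the vectors $\alpha(p)$ and $\beta(p)$ are nonnegative and
$$
\langle\alpha(p),\beta(p)\rangle=0,\qquad N_Q(\alpha(p),\beta(p))>0,
\qquad N_Q(\alpha(p),\beta(p))\equiv\pm c_\Delta(p)\pmod p.
$$
\end{thm}
\begin{proof}
We write $M_j,H$ for $M_j(p),H(p)$. Choose an even integer $n_0$ such
that, for all large $p$, the number $q=p^{n_0}$ is larger than
$P_1,P_2,P_3$, $H$ and $2\sum_jM_j$. We apply Lemma \ref{lem_coeff} with
the six variables $x_0,u,v_1,v_2,v_3,v_4$ and the following ten
polynomials:
\begin{align*}
K_i&=e_{P_i}[P_iu+v_i+(P_i-1)x_0]\quad(i=1,2,3),&
K_4&=e_1[v_4+v_2+x_0],\\
\Psi_i&=e_1[u+v_i]\quad(i=1,2,3),&
\Psi_4&=e_1[u+v_2-v_3],\\
\Psi_5&=e_1[u-x_0],&
\Psi_6&=e_2[u+v_2+v_4].
\end{align*}
The exponent of each $K_i$ is $q-1$, and the exponent of $\Psi_j$ is
$M_j$. The monomial $x^D$ is $x_0^{D_0}u^H(v_1v_2v_3v_4)^{q-1}$, where
$$
D_0=(P_1+P_2+P_3-3)(q-1)+\sum_{j=1}^6M_j+M_6-H\ge0.
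$$
The assumptions \eqref{eq_assume} hold.

Let us compute the coefficient of $x^D$ in
$\prod_iK_i^{q-1}\prod_j\Psi_j^{M_j}$ modulo $p$. By homogeneity we may
put $x_0=1$. For $i\le3$ we have
$$
K_i\equiv[t^{P_i}]\,(1+u^{P_i}t^{P_i})(1+v_it)(1+t)^{P_i-1}
=v_i+u^{P_i}.
$$
We also have $K_4=v_4+v_2+1$ and $\Psi_6=u(v_2+v_4)+v_2v_4$. Since
$M_6<q$, Lemma \ref{lem_subst} shows that taking the coefficient of
$v_4^{q-1}$ removes the factor $K_4^{q-1}$ and puts $v_4=-1-v_2$. This
turns $\Psi_6$ into $-u-v_2-v_2^2$. The product $\prod_j\Psi_j^{M_j}$ now
has degree at most $2\sum_jM_j<q$ in each of $v_1,v_2,v_3$. So taking the
coefficient of $(v_1v_2v_3)^{q-1}$ removes the other factors $K_i^{q-1}$
and puts $v_i=-u^{P_i}$. This turns $\Psi_j$ into
$u-\varphi_j(u^{P_1},u^{P_2},u^{P_3})$ for $j\le5$, and into the opposite
of this polynomial for $j=6$. Hence the coefficient of $x^D$ is
$(-1)^{M_6}c_\Delta(p)$.

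Lemma \ref{lem_coeff} gives a quiver with $6+10$ vertices and dimension
vectors that have the three required properties. It remains to make the
quiver independent of $p$ and $\Delta$. Each coefficient $a_{ij}$ above
is one of $0$, $1$, $-1$, $P_k$, $P_k-1$. So it has the form
$\gamma^2-\varepsilon$, where $\gamma$ is $0$, $1$ or $p^{n_k/2}$, and
where $\varepsilon\in\{0,1\}$ depends only on the pair $(i,j)$. We have
$$
m_{ij}=q(\gamma^2-\varepsilon+q)=b_1^2+b_2(b_2+\varepsilon),\qquad
b_1=\gamma p^{n_0/2},\quad b_2=q-\varepsilon.
$$
For each of the $60$ pairs $(i,j)$, split the arrows from $i$ to $j$ into
two sets of sizes $b_1^2$ and $b_2(b_2+\varepsilon)$, and resolve both
sets. The resulting quiver $Q$ has $16+3\cdot120=376$ vertices and
$5\cdot120=600$ arrows. It has no oriented cycles and no multiple arrows,
and it depends neither on $p$ nor on $\Delta$. The three properties are
preserved, by Lemma \ref{lem_replace}. By \eqref{eq_dimvect} and
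Definition \ref{df_replace}, all entries of the dimension vectors are
polynomials in $p$ with integer coefficients.
\end{proof}

\subsection{The number of points}
Our next goal is to express $\#X(\bbF_p)$ in terms of some $c_\Delta(p)$.
The first step is a variant of the classical argument of Chevalley and
Warning.

\begin{lem}\label{lem_count}
Let $X$ be a scheme of finite type over $\bbZ$. There are $n\ge1$,
polynomials $f,g\in\bbZ[x_1,\dots,x_n]$ and $\eta\in\bbN^n$ such that
for every prime $p$ we have
$$
\#X(\bbF_p)\equiv[x^{(p-1)\eta}]\,gf^{p-1}\pmod p.
$$
\end{lem}
\begin{proof}
Partition $X$ into finitely many locally closed affine subschemes, and
replace $X$ by their disjoint union. This does not change $\#X(\bbF_p)$.
So we may assume that $X=\Spec\bbZ[x_1,\dots,x_k]/(f_1,\dots,f_s)$. Fix
an integer $C\ge1$ with $C\ge\sum_i\deg f_i$. The polynomial
$\chi=\prod_i(1-f_i^{p-1})$ gives the characteristic function of
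$X(\bbF_p)$ in $\bbF_p^k$, and its degree is at most $C(p-1)$. The sum
$\sum_{x\in\bbF_p}x^a$ is $-1$ if $a$ is a positive multiple of $p-1$,
and it is $0$ otherwise. Hence
$$
\#X(\bbF_p)\equiv[(x_1\cdots x_k)^{C(p-1)}]\
(-1)^k\chi\prod_{i=1}^k\sum_{a=0}^{C-1}x_i^{a(p-1)}.
$$
The polynomial on the right expands as a finite sum
$\sum_l\epsilon_lg_l^{p-1}$. Here the signs $\epsilon_l$ and the
polynomials $g_l\in\bbZ[x_1,\dots,x_k]$ do not depend on $p$. Introduce a
variable $t=x_{k+1}$ and put
$$
f=\prod_l(1-tg_l),\qquad g=f\cdot\sum_l\frac{\epsilon_l}{1-tg_l}.
$$
Both are polynomials. Modulo the ideal $(p,t^p)$ we have $f^p\equiv1$,
and so $gf^{p-1}\equiv g/f$. Thus
$[t^{p-1}]gf^{p-1}\equiv\sum_l\epsilon_lg_l^{p-1}$ modulo $p$. We take
$n=k+1$ and $\eta=(C,\dots,C,1)$.
\end{proof}

\subsection{Arrays}
The number of variables in Lemma \ref{lem_count} depends on $X$. To
remove this dependence, we compute $f$ and $g$ on a rectangular grid.
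Then we store the exponents of all variables of the grid in the $p$-adic
digits of a single exponent.

\begin{df}
An \emph{array} of width $L\ge2$ and depth $T\ge1$ is a choice of an
index $j(\tau,c)\in[1,6]$ for each $\tau\in[1,T]$ and $c\in[1,L]$. We
require that $\varphi_{j(\tau,1)}$ does not involve $w_1$ and that
$\varphi_{j(\tau,L)}$ does not involve $w_3$. The \emph{entries} of the
array are the polynomials $z_{\tau,c}\in\bbZ[x_1,\dots,x_L]$ defined by
$$
z_{0,c}=x_c,\qquad
z_{\tau,c}=\varphi_{j(\tau,c)}(z_{\tau-1,c-1},z_{\tau-1,c},
z_{\tau-1,c+1}).
$$
\end{df}

\begin{lem}\label{lem_array}
Let $f,g\in\bbZ[x_1,\dots,x_n]$. There are $e\in\bbN$ and an array of
width $L\ge n$ such that $z_{T,1}=2^ef$ and $z_{T,2}=2^eg$.
\end{lem}
\begin{proof}
Let $\Sigma$ be the smallest set of polynomials that contains
$1,x_1,\dots,x_n$ and is stable under subtraction and under
$z\mapsto z-z^2$. It is an additive group that is stable under squaring.
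So $z,z'\in\Sigma$ implies $2zz'=(z+z')^2-z^2-z'^2\in\Sigma$. Hence
$2^ef$ and $2^eg$ belong to $\Sigma$ for large $e$.

In passing from one row of an array to the next, we can keep any entry by
using $\varphi_2$. With $\varphi_1$ and $\varphi_3$ we can exchange two
neighbouring entries, or copy an entry to a neighbouring column. With
$\varphi_4$, $\varphi_5$, $\varphi_6$ we can subtract two neighbouring
entries, write $1$, or apply $z\mapsto z-z^2$. So, with enough spare
columns, any finite computation in $\Sigma$ can be carried out, and its
results can be moved to the first two columns.
\end{proof}

\begin{thm}\label{thm_datum}
Let $X$ be a scheme of finite type over $\bbZ$. There are a datum
$\Delta$ and $e\in\bbN$ such that $c_\Delta(p)=2^e\,\#X(\bbF_p)$ in
$\bbF_p$ for all large primes $p$.
\end{thm}
\begin{proof}
Take $f,g,\eta$ as in Lemma \ref{lem_count} and an array as in Lemma
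\ref{lem_array}. Put $\eta_c=0$ for $n<c\le L$. Let $p>2^T$. We work over
$\bbF_p$, with variables $u_{\tau,c}$ for $\tau\in[0,T]$ and $c\in[1,L]$.
We identify $u_{0,c}$ with $x_c$. Put
$$
\Phi=\prod_{\tau=1}^T\prod_{c=1}^L\big(u_{\tau,c}-
\varphi_{j(\tau,c)}(u_{\tau-1,c-1},u_{\tau-1,c},u_{\tau-1,c+1})
\big)^{p^2-1}.
$$
In the product $\Phi\cdot u_{T,1}^{p-1}u_{T,2}$ we take the coefficients
of all $u_{\tau,c}^{p^2-1}$, row by row, for $\tau=T,T-1,\dots,1$. By
Lemma \ref{lem_subst}, each such operation removes one factor of $\Phi$
and makes the corresponding substitution in the cofactor. The lemma
applies for the following reasons. The remaining factors of $\Phi$ do not
involve $u_{\tau,c}$. The cofactor has degree $p$ at the start, and each
row at most doubles its degree, which thus stays at most $2^Tp<p^2$. The
result is
$$
z_{T,1}^{p-1}z_{T,2}=2^{ep}gf^{p-1}=2^egf^{p-1}.
$$
By Lemma \ref{lem_count} we get
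\begin{equation}\label{eq_Phi}
2^e\,\#X(\bbF_p)=\Big[\prod_{\tau,c}u_{\tau,c}^{H_{\tau,c}}\Big]\Phi,
\end{equation}
where $H_{0,c}=(p-1)\eta_c$, $H_{T,1}=p^2-p$, $H_{T,2}=p^2-2$, and
$H_{\tau,c}=p^2-1$ in all other cases.

Put $P=p^4$ and $\iota(\tau,c)=(T-\tau)L+c-1$. The map $\iota$ is
injective. We make the Kronecker substitution
$$
u_{\tau,c}\mapsto u^{P^{\iota(\tau,c)}}.
$$
It is injective on the monomials whose exponents are all less than $P$.
Each variable occurs in at most four factors of $\Phi$, so its degree in
$\Phi$ is at most $8(p^2-1)<P$. For large $p$ we also have
$H_{\tau,c}<P$. So the coefficient in \eqref{eq_Phi} equals the
coefficient of $u^H$ in the image of $\Phi$, where
$$
H=\sum_{\tau,c}H_{\tau,c}\,P^{\iota(\tau,c)}.
$$

We have $\iota(\tau-1,c+s)=\iota(\tau,c)+L+s$. Moreover,
$\psi(u^P)=\psi(u)^P$ for each $\psi\in\bbF_p[u]$. So the image of the
factor of $\Phi$ with index $(\tau,c)$ is
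$$
\big(u-\varphi_{j(\tau,c)}(u^{P^{L-1}},u^{P^L},u^{P^{L+1}})
\big)^{(p^2-1)P^{\iota(\tau,c)}}.
$$
The polynomial inside the outer brackets depends only on the index
$j(\tau,c)$. Put
$$
(n_1,n_2,n_3)=(4L-4,\,4L,\,4L+4),\qquad
M_j=(p^2-1)\sum_{j(\tau,c)=j}P^{\iota(\tau,c)}.
$$
The numbers $H$ and $M_j$ are polynomials in $p$ with integer
coefficients. They define a datum $\Delta$ for which the right hand side
of \eqref{eq_Phi} is $c_\Delta(p)$.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{thm_sec3}]
Apply Theorem \ref{thm_sec2} to the quiver $Q$ of Theorem
\ref{thm_quiver}. This gives the integer $r$ and the sequence of
vertices. There are $m=976$ blocks and $K=600$ arrows. So \eqref{eq_L}
and Lemma \ref{lem_BS} give $r<3\cdot10^6$.

Let $X$ be given. Take $\Delta$ and $e$ as in Theorem \ref{thm_datum},
and then $\alpha(t),\beta(t)$ as in Theorem \ref{thm_quiver}. By Theorem
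\ref{thm_sec2}(1), the words and the labels attached to
$\alpha(p),\beta(p)$ are the values of a polynomial family
$(y(t),\lambda(t))$. For large $p$ we have
$\langle\alpha(p),\beta(p)\rangle=0$. The integer
$N_Q(\alpha(p),\beta(p))$ is positive, and it is congruent to
$\pm2^e\,\#X(\bbF_p)$ modulo $p$. So it is nonzero in characteristic
zero, and it vanishes in characteristic $p$ if and only if $p$ divides
$\#X(\bbF_p)$. We conclude by Theorem \ref{thm_sec2}(2).
\end{proof}

\subsection{Supersingular primes}
\begin{proof}[Proof of Corollary \ref{coro_intro}]
Let $X$ be the affine curve given by an integral Weierstrass equation of
$E$. At a prime of good reduction we have $\#X(\bbF_p)=p-a_p$, where
$a_p$ is the trace of Frobenius. The reduction is supersingular if and
only if $p$ divides $a_p$. So the first statement follows from Theorem
\ref{thm_sec3}.

By Elkies \cite{El}, every elliptic curve over $\bbQ$ has infinitely many
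supersingular primes. By Serre \cite{Se}, these primes have density zero
if $E$ has no complex multiplication. On the other hand, consider a set
of primes that is defined, up to finitely many exceptions, by a condition
on the Frobenius class in a finite Galois extension of $\bbQ$. By the
Chebotarev density theorem, such a set is finite or has positive density.
So the set of supersingular primes is not of this form. Congruence
conditions are the case of cyclotomic extensions.
\end{proof}

\begin{rk}
If a quiver contains $\Gamma$ as a full subquiver, then the algebras
$R_{\nu,\bfk}$ of $\Gamma$ are among its KLR-algebras. So Theorem
\ref{thm_sec3} and Corollary \ref{coro_intro} also apply to the
KLR-algebras of types $A$ and $D$, finite or affine, in every
sufficiently large rank.
\end{rk}

\end{document}
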